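# Heavy-tailed covariance estimation in polynomial time: the exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Catoni showed that under a fourth-moment condition the Gram matrix of a random vector in $\mathbb R^d$ can be estimated with the Gaussian relative error $\sqrt{(d+\log(1/\delta))/n}$. His estimator takes exponential time. We give a polynomial-time estimator that works under the same assumption and loses only a factor $d^{1/6}\log n$. We also show that the exponent $1/6$ cannot be improved if the planted sparse vector problem is hard, and we prove the corresponding low-degree bound unconditionally. At confidence $1-e^{-d}$ the resulting rate is $d^{2/3}/\sqrt n$. The previous record was $d^{3/4}/\sqrt n$ and required certified eighth moments. Along the way we improve the polynomial-time approximation factor for the $2\to4$ norm from $d^{1/8}$ to $d^{1/16+\eta}$.

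## 1. Introduction

Let $X\in\mathbb R^d$ have Gram matrix $G=\mathbb E XX^\top$. Assume only that, for some $\kappa\ge1$,
$$\mathbb E\langle X,v\rangle^4\le\kappa\,(v^\top Gv)^2\qquad\text{for all }v.\tag{K}$$
We call (K) *certified* if the difference of its two sides is a sum of squares (SoS) of polynomials in $v$. An estimate $\hat G$ has *relative error* $a$ if $(1-a)G\preceq\hat G\preceq(1+a)G$.

Catoni [1, Prop. 1.2] achieves relative error $O(\sqrt{\kappa(d+\log(1/\delta))/n})$ from $n$ samples, with probability $1-\delta$. His estimator solves a program indexed by a net of the sphere. Later dimension-free estimators [2, 3] are not known to be efficiently computable either.

For the mean, the Gaussian rate is attainable in polynomial time [4]. Whether this is so for covariance has been open [5, 6]. The table gives the known errors at the benchmark $\delta=e^{-d}$, for bounded $\kappa$ and ignoring logarithms.

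| Source | Assumption | Time | Error |
|---|---|---|---|
| Catoni [1] | (K) | exponential | $d^{1/2}/\sqrt n$ |
| Ostrovskii–Rudi [7], after Minsker [8] | (K) | polynomial | $d/\sqrt n$ |
| Cherapanamjeri et al. [5] | certified eighth moments | polynomial | $d^{3/4}/\sqrt n$, relative to $\Vert G\Vert$ |
| **This paper** | (K) | polynomial | $d^{2/3}/\sqrt n$ |

The authors of [5] ask whether high confidence creates a computational gap, and whether $3/4$ is the right exponent.

Two results on adversarial contamination are closely related. Diakonikolas, Hopkins, Pensia and Tiegel [9] treat Gaussian and sub-Gaussian data with $k$ outliers. They obtain constant relative error once $n$ exceeds $d+(dk)^{2/3}$ by a small power of $d$. Hopkins and Tiegel [10] show that every fourth-moment bound has an SoS proof after a loss of $d^{1/2}$. This gives error $d^{1/4}\sqrt{k/n}$ for polynomially large samples with bounded empirical fourth moments.

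### Results

Throughout, $C$ and the constants in $\lesssim$ are absolute, and $n\ge2$. Negative powers of singular matrices are taken on their range.

**Theorem 1 (estimator).** Fix $\gamma\in(1/4,1/3]$. There is a randomized polynomial-time algorithm, whose input is $n$ points and an integer $k\ge d$, with the following guarantee. Let the points be independent copies of a vector satisfying (K), of which up to $k$ may then be replaced adversarially. If
$$a:=C\log n\,\sqrt{\frac{\kappa\,\big((dk)^{2/3}+k\,d^{\gamma}\big)}{n}}\le\frac12,$$
then the output has relative error $a$ with probability at least $1-e^{-k}$. If (K) is certified, $d^\gamma$ can be replaced by $1$.

Taking $k=d+\lceil\log(1/\delta)\rceil$ and $\gamma=1/3$ gives
$$a\lesssim d^{1/6}\log n\,\sqrt{\frac{\kappa\,(d+\log(1/\delta))}{n}}.\tag{1}$$
The algorithm needs no information about $G$ or $\kappa$. Covariance with an unknown mean is handled by applying it to $(X,1)$, as in [1, §3].

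For the lower bound, fix $\varepsilon\in(0,1)$ and a unit vector $u$. Let $Q_{u,q}$ be the distribution that is standard Gaussian on $u^\perp$ and has an independent component along $u$ with law
$$(1-q)\,\mathcal N\big(0,\tfrac12\big)+q\,\mathcal N\big(0,\tfrac12+\tfrac1{2\varepsilon}\big).$$
The *planted sparse vector* problem $\mathrm{PSV}(d,m,\varepsilon)$ is to distinguish two hypotheses from $m$ independent samples. Under $H_0$ they come from $\mathcal N(0,I)$. Under $H_1$ they come from $Q_{u,\varepsilon}$, with $u$ uniformly random.

**Hardness assumption.** For every fixed $c>0$, no polynomial-time test solves PSV with error probability $o(1)$ when $d\le m\le\varepsilon^2d^{2-c}$.

This is the threshold identified by Mao and Wein [11]. Our version arises from their Bernoulli–Gaussian detection problem by adding Gaussian noise, so it is at least as hard.

**Theorem 2 (lower bound).** Fix $\eta\in(0,1/4)$ and let $d\to\infty$, with $d^{1/2+2\eta}\le k\le d^{2-3\eta}$. Put
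$$m=\lceil(dk)^{2/3}d^{-\eta}\rceil,\qquad\varepsilon=\frac k{2m\log d},$$
and let $m\le n\le\operatorname{poly}(d)$. Then $d\le m\le\varepsilon^2d^{2-2\eta}$ for large $d$, and the following hold.

(a) Suppose an estimator has relative error $\frac1{16}\sqrt{m/n}$, with probability at least $1-e^{-k}$, on $n$ uncontaminated samples from every centered distribution satisfying certified (K) with $\kappa=16$. Then one call to it, plus polynomial time, solves $\mathrm{PSV}(d,m,\varepsilon)$ with error probability $o(1)$.

(b) Unconditionally, every polynomial $f$ of degree at most $d^\eta$ in the PSV samples satisfies $|\mathbb E_{H_1}f-\mathbb E_{H_0}f|\le o(1)\sqrt{\operatorname{Var}_{H_0}f}$.

Under the hardness assumption, Catoni's guarantee therefore cannot be attained in polynomial time, and the exponent $1/6$ in (1) is optimal. More precisely, the optimal polynomial-time rate is $(dk)^{1/3}/\sqrt n$ for $d\le k\le d^{5/4}$, up to arbitrarily small powers of $d$. For certified distributions this extends to $k\le d^{2-3\eta}$.

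**Theorem 3 (certificates).** Fix $\gamma>1/4$. Let $\mu$ be a finite measure on $\mathbb R^d$ such that
$$T(v):=\int\langle x,v\rangle^4\,d\mu(x)\le\|v\|^4\qquad\text{for all }v.\tag{2}$$
Then $7d^\gamma-T(v)=\sigma_0(v)+\sigma_1(v)(1-\|v\|^2)$ for sums of squares $\sigma_0,\sigma_1$ whose degrees depend only on $\gamma$.

Apply this to the suitably scaled rows of a matrix with $d$ columns. It follows that constant-degree SoS approximates the $2\to4$ norm within a factor $O(d^{1/16+\eta})$, for every fixed $\eta>0$. The best previous factor was $d^{1/8}$ [10].

**Corollary 4 (least squares).** Let $(X,Y)\in\mathbb R^{d+1}$ satisfy (K), and let $\theta_*$ minimize $R(\theta)=\mathbb E(Y-\langle\theta,X\rangle)^2$. Put $k=d+\lceil\log(3/\delta)\rceil$. If $n\ge C\kappa\,d^{1/3}k\log^4n$, a polynomial-time estimator based on $n$ independent samples achieves, with probability at least $1-\delta$,
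$$R(\hat\theta)-R(\theta_*)\lesssim\frac{\kappa k}n\,R(\theta_*).$$

This is Catoni's risk bound [1, §4.2], with $G$ unknown and arbitrary. At $\delta=e^{-d}$ it needs $\tilde O(d^{4/3})$ samples. The algorithm of [5] needs $\tilde O(d^{3/2})$ samples, $G=I$ and certified eighth moments. For known $G$, see Depersin [12].

**Scope.** Hardness against all polynomial-time algorithms is conditional on the assumption above. Under (K) alone we do not determine the optimal rate for $\log(1/\delta)\ll d$ or $\log(1/\delta)\gg d^{5/4}$. For $\log(1/\delta)\ll d^{1/3}$, the bound of [7] is better than (1). Our running time is a polynomial of large degree.

### Method

Like [9], we certify that no small subset of the sample carries much energy in any direction. To do this with only four moments, we split $xx^\top$ along the spectrum of the population fourth-moment operator.

- The high part has small rank, so the sample inherits the population certificate of Theorem 3.
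- For the low part we use the identity $v^\top L_iL_jv=v^\top L_jL_iv$ for symmetric $L_i,L_j$. The block matrix $(L_jL_i)_{i\ne j}$ has much smaller norm than $(L_iL_j)_{i\ne j}$. Reshufflings of this kind appear in tensor PCA [13].

An inequality of Talagrand raises the success probability to $1-e^{-k}$, and a filter in the style of [14] produces the estimator.

We repeatedly use two consequences of (2). For matrices $U,V,\Theta$,
$$\int\|Ux\|^2\|Vx\|^2d\mu\le\|U\|_F^2\|V\|_F^2,\qquad\iint(x^\top\Theta y)^4\,d\mu(x)\,d\mu(y)\le\|\Theta\|_F^4.\tag{3}$$
For the first, expand in the rows of $U$ and $V$ and use Cauchy–Schwarz. For the second, integrate over $x$ using (2), then apply the first inequality.

## 2. Proof of Theorem 3

Choose $h\ge0$ so that $t=4\cdot3^h$ satisfies $t/(4t-4)\le\gamma$. We may assume $T\not\equiv0$. Let
$$\Phi(v)=\int\langle x,v\rangle^3x\,d\mu(x),$$
and write $\Phi^j$ for its $j$-th iterate. We bound $T(\Phi^{h+1}(v))$ from above and below.

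Let $\mathcal C$ be the cone of polynomials $\sigma_0+\sigma_1(1-\|v\|^2)$ with $\sigma_0,\sigma_1$ SoS. It is closed under products. An integral of squares of polynomials of bounded degree is SoS, so $T\in\mathcal C$.

For $f,g\in\mathbb R[v,1/T]$, write $f\succcurlyeq g$ if $T^j(f-g)\in\mathcal C$ for some $j\ge0$. The elements that are $\succcurlyeq0$ are closed under sums and products, and include $T$, $1/T$ and all squares. All degrees and powers of $T$ below are bounded in terms of $h$.

**Step 1: a small coefficient tensor.** We claim that $T(\Phi^h(v))=\langle p,v^{\otimes t}\rangle$ for a tensor $p$ with $\|p\|^2\le d^{t/2}$.

Define $U_0=I$ and $U_{j+1}=\int x\,\big((U_j^\top x)^{\otimes3}\big)^\top d\mu(x)$, so that $\Phi^j(v)=U_jv^{\otimes3^j}$. Put $\Theta_j=U_jU_j^\top$. For any matrix $W$, Hölder's inequality and (3) give
$$\langle\Theta_{j+1},W\rangle=\iint(x^\top\Theta_jy)^3(x^\top Wy)\,d\mu\,d\mu\le\|\Theta_j\|_F^3\,\|W\|_F.$$
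Hence $\|\Theta_h\|_F\le d^{3^h/2}$. Take $p=\int(U_h^\top x)^{\otimes4}d\mu$. Then $\|p\|^2=\iint(x^\top\Theta_hy)^4\,d\mu\,d\mu\le d^{t/2}$.

**Step 2: the upper bound.** For any tensor $p$ of order $t$, we claim that
$$W_p:=\int\langle p,x_1\otimes\cdots\otimes x_t\rangle^2\ \bigotimes_{i=1}^tx_ix_i^\top\ d\mu^{\otimes t}\preceq\|p\|^2I.$$
This is a form of the multiplicativity of entanglement-breaking maps [15]. It is trivial in order $0$. Let $p[x]$ be the contraction of the first index of $p$ with $x$. By induction on the order and (3),
$$W_p=\int xx^\top\otimes W_{p[x]}\,d\mu\preceq\Big(\int\|p[x]\|^2xx^\top d\mu\Big)\otimes I\preceq\|p\|^2I.$$

Now take $p$ from Step 1, and set
$$\varphi=\langle p,x_1\otimes\cdots\otimes x_t\rangle\prod_i\langle x_i,v\rangle,\qquad\psi=\prod_i\langle x_i,v\rangle^2.$$
Integrating against $\mu^{\otimes t}$ gives
$$\int\varphi\psi=T(\Phi^{h+1}(v)),\qquad\int\psi^2=T(v)^t,\qquad\int\varphi^2=\langle v^{\otimes t},W_pv^{\otimes t}\rangle\preccurlyeq d^{t/2}.$$
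By Lagrange's identity, $\int\varphi^2\int\psi^2-(\int\varphi\psi)^2$ is SoS. Therefore
$$T(\Phi^{h+1}(v))^2\preccurlyeq d^{t/2}\,T(v)^t.\tag{4}$$

**Step 3: the lower bound.** We give an SoS form of the familiar monotonicity of power iteration for a convex form. Put
$$\Lambda=T(v)/3,\qquad z_0=v,\qquad z_{j+1}=\Phi(z_j)/\Lambda,\qquad\mathcal E(z)=T(z)-2\Lambda\|z\|^2.$$
Integrate the identity $b^4-4a^3b+3a^4=(b^2-a^2)^2+2a^2(b-a)^2$ with $a=\langle x,z_j\rangle$ and $b=\langle x,z_{j+1}\rangle$. This gives
$$T(z_{j+1})\succcurlyeq4\Lambda\|z_{j+1}\|^2-3T(z_j).$$
Since $T(z_j)=\Lambda\langle z_{j+1},z_j\rangle$, it follows that
$$\mathcal E(z_{j+1})-\mathcal E(z_j)\succcurlyeq2\Lambda\|z_{j+1}-z_j\|^2\succcurlyeq0.$$
Thus $T(z_{h+1})\succcurlyeq\mathcal E(z_{h+1})\succcurlyeq\mathcal E(v)\succcurlyeq\Lambda$.

By homogeneity, $T(z_{h+1})=\Lambda^{2-3t/2}\,T(\Phi^{h+1}(v))$. So $T(\Phi^{h+1}(v))\succcurlyeq\Lambda^{3t/2-1}$. Squaring and using (4), we get
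$$T^{2t-2}\preccurlyeq3^{3t-2}d^{t/2}\le(7d^\gamma)^{2t-2}.$$

**Step 4: removing denominators.** Put $r=T/(7d^\gamma)$ and $q=2t-2$. We have shown that $r^m-r^{m+q}\in\mathcal C$ for some $m$. Since $r$ is SoS, so is
$$r^{m+q}-r^m-q(r-1)=(r-1)^2\sum_{j=m}^{m+q-1}\ \sum_{i=0}^{j-1}r^i.$$
Adding the two gives $q(1-r)\in\mathcal C$. ∎

## 3. A certificate for heavy-tailed samples

### 3.1 The relaxation

Put $s=16k$ and $\ell=\log n$. Fix an even $D\ge4$ that is at least the degree of the certificate in Theorem 3.

A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ in $v\in\mathbb R^d$ and $w\in\mathbb R^n$. It must satisfy, whenever the degrees allow,
$$\tilde{\mathbb E}1=1,\qquad\tilde{\mathbb E}[q\,(w_i^2-w_i)]=0,\qquad\tilde{\mathbb E}[q^2g]\ge0\quad\text{for }g\in\Big\{1,\ 1-\|v\|^2,\ s-\sum_iw_i\Big\}.$$
Such functionals obey the Cauchy–Schwarz inequality, and $\tilde{\mathbb E}\sum_iw_i^2\|v\|^2\le s$. For points $x_I=(x_i)_{i\in I}$, where $I\subseteq[n]$, define
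$$\operatorname{val}(x_I)=\max_{\tilde{\mathbb E}}\ \sum_{i\in I}\tilde{\mathbb E}\big[w_i\langle x_i,v\rangle^2\big].$$
This is a semidefinite program of polynomial size. It has three properties.

- **(V1)** Each summand is nonnegative, so val is monotone and subadditive in $I$.
- **(V2)** For $S\subseteq I$ with $|S|\le s$, we have $\|\sum_{i\in S}x_ix_i^\top\|\le\operatorname{val}(x_I)\le\|\sum_{i\in I}x_ix_i^\top\|$.
- **(V3)** For any $d\times d$ matrix $U$, we have $\operatorname{val}((Ux_i)_{i\in I})\le\|U\|^2\operatorname{val}(x_I)$.

Property (V1) and the upper bound in (V2) hold because $w_i$ and $1-w_i$ equal their squares under $\tilde{\mathbb E}$. The lower bound in (V2) follows by evaluating at an actual point $(v,w)$. For (V3), the substitution $v\mapsto U^\top v/\|U\|$ preserves the constraints.

### 3.2 Two random matrix bounds

The first is Rudelson's inequality [16], in the form we need.

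**Lemma 5.** Let $W_1,\dots,W_n$ be independent, bounded, positive semidefinite random operators on a separable Hilbert space, each of rank at most $r$. Then
$$\mathbb E\Big\|\sum_iW_i\Big\|\le2\Big\|\sum_i\mathbb EW_i\Big\|+8\log(2nr)\,\mathbb E\max_i\|W_i\|.$$

*Proof.* Call the left side $e$. Symmetrize, and apply the matrix Khintchine inequality conditionally on the $W_i$, whose ranges span at most $nr$ dimensions. Since $\sum W_i^2\preceq\max_i\|W_i\|\sum W_i$, this gives
$$e\le\Big\|\sum_i\mathbb EW_i\Big\|+2\sqrt{2\log(2nr)\cdot e\cdot\mathbb E\max_i\|W_i\|}.$$
Solve for $e$. ∎

**Lemma 6.** Let $x_1,\dots,x_n$ be independent with law $\mu/n$. Let $B(x,y)=B(y,x)^\top$ be a kernel with values in $q\times q$ matrices, where $q\le n$. Suppose that for all $x,y$,
$$\|B(x,y)\|\le b,\qquad\Big\|\int B(x,y)B(x,y)^\top d\mu(y)\Big\|\le b^2.$$
Suppose also that the integral operator of $B$ on $L^2(\mu;\mathbb R^q)$ has norm at most $\beta$. Then the block matrix $\mathbf B=(B(x_i,x_j)\mathbf 1_{i\ne j})_{i,j}$ satisfies $\mathbb E\|\mathbf B\|\lesssim\beta+\ell b$.

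*Proof.* The matrix $\mathbf B$ is four times the average of its restrictions to $J\times J^c$ over all $J\subseteq[n]$. So it suffices to bound one such restriction.

Let $K(y)$ be the block column $(B(x_i,y))_{i\in J}$. The squared norm of the restriction is $\|\sum_{j\notin J}K(x_j)K(x_j)^\top\|$. Apply Lemma 5 conditionally on $x_J$. The expected squared norm is at most
$$2\,\mathbb E\Big\|\int K(y)K(y)^\top d\mu(y)\Big\|+C\ell\,\mathbb E\max_{j\notin J}\|K(x_j)\|^2.$$

For the first term, define $R_xg=\int B(x,y)g(y)\,d\mu(y)$. The matrix $\int KK^\top d\mu$ has blocks $R_{x_i}R_{x_{i'}}^*$, so its norm equals $\|\sum_{i\in J}R_{x_i}^*R_{x_i}\|$. Each summand has norm at most $b^2$, and the sum of their expectations has norm at most $\beta^2$. By Lemma 5 the first term is $\lesssim\beta^2+\ell b^2$.

For the second term,
$$\max_{j\notin J}\|K(x_j)\|^2=\Big\|\sum_{i\in J}\ \bigoplus_{j\notin J}B(x_i,x_j)^\top B(x_i,x_j)\Big\|.$$
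Condition on $x_{J^c}$. Each summand, and the sum of their expectations, has norm at most $b^2$. By Lemma 5 the second term is $\lesssim\ell^2b^2$. ∎

### 3.3 The main estimate

**Proposition 7.** Let $x_1,\dots,x_n$ be independent with law $\mu/n$, where $\mu$ satisfies (2), and let $d\le k\le n$. Suppose that $\tilde{\mathbb E}\,T(v)\le c_*$ for every pseudo-expectation. Put $N=(dk)^{2/3}$ and $I_0=\{i:\|x_i\|^2\le\sqrt N\}$. Then
$$\mathbb E|I_0^c|\le k,\qquad\mathbb E\operatorname{val}(x_{I_0})\lesssim\ell\sqrt{N+kc_*}.$$

*Proof.* Put $\rho=(d^2/k)^{1/3}$. Since $k\ge d$,
$$N=k\rho=d^2/\rho^2,\qquad\max(\rho,\rho^2)\le d^{2/3}\le\sqrt N.\tag{5}$$
By (3), $\int\|x\|^4d\mu\le d^2$. Hence $\mathbb E|I_0^c|\le d^2/N\le k$.

**Step 1: the spectral split.** Equip the $d\times d$ matrices with the Frobenius inner product. Define the positive semidefinite operator
$$MW=\int(x^\top Wx)\,xx^\top d\mu(x).$$
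By (3),
$$\operatorname{tr}M^2=\iint\langle x,y\rangle^4\,d\mu\,d\mu\le d^2,\qquad\langle ur^\top,M(ur^\top)\rangle\le\|u\|^2\|r\|^2.\tag{6}$$
Let $\Pi$ be the spectral projection of $M$ onto its eigenvalues greater than $\rho$. Set
$$H(x)=\Pi(xx^\top),\qquad L(x)=xx^\top-H(x).$$
Both are symmetric matrices. We have $\int\|H\|_F^2\,d\mu=\operatorname{tr}(\Pi M)\le d^2/\rho$, and for every $W$,
$$\int\langle L(x),W\rangle^2d\mu\le\min\big\{\rho\|W\|_F^2,\ \langle W,MW\rangle\big\}.\tag{7}$$

Call $x$ *regular* if $\|x\|^2\le\rho$ and $\|H(x)\|_F^2\le\rho$. For regular $x$ and a unit vector $u$, (6) gives
$$|u^\top H(x)u|\le\|H(x)\|_F\,\|\Pi(uu^\top)\|_F\le\rho^{1/2}\rho^{-1/2}=1.$$
So $\|H(x)\|\le1$.

**Step 2: irregular points.** By Markov's inequality, the irregular points have $\mu$-measure at most $2d^2/\rho^2=2N$. By Cauchy–Schwarz and (2), the integral of $xx^\top$ over them has norm at most $\sqrt{2N}$. Lemma 5 and (V2) then show that the irregular points of $I_0$ have expected value $\lesssim\ell\sqrt N$.

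It remains to treat the regular points. From now on all sums run over them, and $H_i=H(x_i)$, $L_i=L(x_i)$. Fix a pseudo-expectation and put
$$F=\tilde{\mathbb E}\sum_iw_i\langle x_i,v\rangle^2=\tilde{\mathbb E}\sum_iw_i\,v^\top H_iv+\tilde{\mathbb E}\sum_iw_i\,v^\top L_iv=:F_H+F_L.$$

**Step 3: the high part.** Regard $\xi_i=M^{-1/2}H_i$ as vectors, and let $Z=\|\sum_i\xi_i\xi_i^\top\|$. Regularity gives $\|\xi_i\|\le1$, and $\mathbb E\sum_i\xi_i\xi_i^\top\preceq\Pi$. So $\mathbb EZ\lesssim\ell$ by Lemma 5.

The quadratic form $Z\langle W,MW\rangle-\sum_i\langle H_i,W\rangle^2$ in $W$ is nonnegative, hence SoS. Substitute $W=vv^\top$ and use Cauchy–Schwarz:
$$F_H\le\sqrt{s\,Z\,\tilde{\mathbb E}T(v)}\le\sqrt{sZc_*}.\tag{8}$$

**Step 4: the low part.** For regular $x,y$ define
$$A(x,y)=\langle x,y\rangle\,\mathbf 1\{|\langle x,y\rangle|>1\},\qquad B(x,y)=L(y)L(x)-A(x,y)\,yx^\top.$$
Set both kernels to zero if either point is irregular. Let $\mathbf A$ and $\mathbf B$ be their matrices as in Lemma 6. By Cauchy–Schwarz,
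$$F_L^2\le\tilde{\mathbb E}\Big\|\sum_iw_iL_iv\Big\|^2=\tilde{\mathbb E}\sum_{i,j}w_iw_j\,v^\top L_jL_iv.$$

For the diagonal terms, use the inequality of quadratic forms $\|L_iv\|^2\le2\rho\langle x_i,v\rangle^2+2\rho\|v\|^2$.

The off-diagonal terms sum to $z^\top\mathbf Bz+\zeta^\top\mathbf A\zeta$, where $z_i=w_iv$ and $\zeta_i=w_i\langle x_i,v\rangle$. Since $\tilde{\mathbb E}\|z\|^2\le s$ and $\tilde{\mathbb E}\|\zeta\|^2=F$, we obtain
$$F_L^2\le(2\rho+\|\mathbf A\|)F+s\,(2\rho+\|\mathbf B\|).$$
Combining this with (8), every pseudo-expectation satisfies
$$F\le2\sqrt{sZc_*}+2\rho+\|\mathbf A\|+2\sqrt{s\,(2\rho+\|\mathbf B\|)}.\tag{9}$$

**Step 5: the norm of $\mathbf A$.** We have $|A|\le\rho$. Both $|A(x,y)|$ and $A(x,y)^2$ are at most $\langle x,y\rangle^4$, whose integral in $y$ is at most $\rho^2$ for regular $x$. By Schur's test, the integral operator of $A$ has norm at most $\rho^2$. Lemma 6 gives
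$$\mathbb E\|\mathbf A\|\lesssim\rho^2+\ell\rho.\tag{10}$$

**Step 6: the norm of $\mathbf B$.** We check the three hypotheses of Lemma 6. All points and integrals here are restricted to the regular set.

*Entries.* Expanding the product,
$$B(x,y)=\big(\langle x,y\rangle-A(x,y)\big)yx^\top-yy^\top H(x)-H(y)xx^\top+H(y)H(x).$$
Each of the four terms has norm at most $\rho$. So $\|B(x,y)\|\le4\rho$.

*Rows.* For a unit vector $u$,
$$B(x,y)^\top u=L(x)L(y)u-A(x,y)\langle y,u\rangle x.$$
Let $r_1,\dots,r_d$ be the rows of $L(x)$. By (6) and (7),
$$\int\|L(x)L(y)u\|^2d\mu(y)=\sum_a\int\langle L(y),r_au^\top\rangle^2d\mu(y)\le\|L(x)\|_F^2\le\|x\|^4\le\rho^2.$$
By (3), also $\|x\|^2\int A(x,y)^2\langle y,u\rangle^2d\mu(y)\le\rho^2$. Hence $\|\int BB^\top d\mu(y)\|\le4\rho^2$.

*The integral operator.* Let $f,g$ be unit vectors in $L^2(\mu;\mathbb R^d)$. By (7) and duality, $\|\int\phi L\,d\mu\|_F^2\le\rho\int\phi^2d\mu$ for every scalar function $\phi$. Therefore, by Cauchy–Schwarz,
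$$\iint f(x)^\top L(y)L(x)g(y)\,d\mu\,d\mu=\sum_{a,b,c}\Big(\int f_aL_{cb}\,d\mu\Big)\Big(\int g_bL_{ac}\,d\mu\Big)\le\rho.$$
Next, $|A(x,y)|\le\langle x,y\rangle^2$, so (3) gives
$$\iint|A(x,y)|\,\langle f(x),y\rangle^2d\mu\,d\mu\le\int\|x\|^2\|f(x)\|^2d\mu\le\rho.$$
The same bound holds with $\langle g(y),x\rangle$ in place of $\langle f(x),y\rangle$. By Cauchy–Schwarz, the kernel $A(x,y)yx^\top$ has operator norm at most $\rho$. So we may take $\beta=2\rho$.

Lemma 6 now gives $\mathbb E\|\mathbf B\|\lesssim\ell\rho$. Insert this, (10) and $\mathbb EZ\lesssim\ell$ into (9), and use (5). The expected value of the regular points is
$$\lesssim\sqrt{\ell kc_*}+\rho^2+\ell\rho+\sqrt{\ell k\rho}\ \lesssim\ \ell\sqrt{N+kc_*}.\qquad∎$$

## 4. Proof of Theorem 1

Let $X_1,\dots,X_n$ be the sample before any replacement. For the analysis only, put
$$x_i=(\kappa n)^{-1/4}G^{-1/2}X_i,$$
and let $\mu$ be $n$ times the law of $x_1$. Then (2) holds. Also $\int xx^\top d\mu=\omega P$, where $\omega=\sqrt{n/\kappa}$ and $P$ is the projection onto the range of $G$.

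By Theorem 3 we may take $c_*=7d^\gamma$ in Proposition 7. If (K) is certified, we may take $c_*=1$. Put
$$\lambda=C_1\ell\sqrt{N+kc_*}\ge\sqrt k,\qquad\alpha=\lambda/\omega,$$
with $C_1$ a large constant. Taking $C$ in Theorem 1 large enough, we may assume that $\alpha$ is smaller than any fixed constant. It then suffices to achieve relative error $O(\alpha)$.

### 4.1 A good subset exists with high probability

**Lemma 8.** With probability at least $1-\frac23e^{-k}$, whichever $k$ indices are replaced, there is a set $I$ of unreplaced indices such that
$$|I^c|\le s,\qquad\operatorname{val}(x_I)\le\lambda,\qquad\Big\|\sum_{i\in I}x_ix_i^\top-\omega P\Big\|\lesssim\lambda.$$

Isoperimetry was used for a similar purpose in [17]. Hamming concentration would discard $\sqrt{nk}$ points, so we use a different inequality.

*Proof.* Let $\mathcal A$ be the set of samples whose value is at most $\lambda/2$ after deleting some set of at most $4k$ points. By Proposition 7 and Markov's inequality, $\mathbb P(\mathcal A)\ge1/2$.

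Talagrand's two-point inequality [18, Thm 3.1.1] states that, under any product measure,
$$\mathbb P\Big(\min_{y,y'\in\mathcal A}\#\big\{i:x_i\notin\{y_i,y_i'\}\big\}\ge j\Big)\le2^{-j}\,\mathbb P(\mathcal A)^{-2}.$$
Take $j=7k$, so that the right side is at most $e^{-k}/3$. Outside this event, all but $7k+4k+4k$ indices lie in the union of two sets, each of value at most $\lambda/2$. Remove the replaced indices from this union to obtain $I$. By (V1), the first two claims hold.

For the third claim, take a $1/4$-net of the unit sphere of the range of $P$, of size at most $9^d$. For $v$ in the net, let
$$f_v(x)=\min\{\langle x,v\rangle^2,\ \lambda/k\}.$$
By (2), $\int f_v^2\,d\mu\le1$ and $0\le\omega-\int f_v\,d\mu\le k/\lambda\le\lambda$. Bernstein's inequality shows that, except with probability $2\cdot9^de^{-6k}\le e^{-k}/3$, every $v$ in the net satisfies
$$\Big|\sum_{i=1}^nf_v(x_i)-\omega\Big|\le\lambda+\sqrt{12k}+6\lambda\lesssim\lambda.$$

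By (V2), any $k$ of the terms $\langle x_i,v\rangle^2$ with $i\in I$ sum to at most $\lambda$. So fewer than $k$ of them exceed $\lambda/k$, and these sum to at most $\lambda$. The indices outside $I$ contribute at most $16\lambda$ to $\sum_if_v(x_i)$.

Hence $|\sum_{i\in I}\langle x_i,v\rangle^2-\omega|\lesssim\lambda$ on the net. The operator norm is at most twice the maximum over the net. ∎

### 4.2 The algorithm

Let $\bar X_1,\dots,\bar X_n$ be the input points. Start with $J=[n]$ and run $8s$ rounds of the following.

1. Compute $S=\sum_{i\in J}\bar X_i\bar X_i^\top$.
2. Compute $V=\operatorname{val}((S^{-1/2}\bar X_i)_{i\in J})$ and an optimal $\tilde{\mathbb E}$. If $V=0$, output $S/n$ and stop.
3. Delete one index from $J$, choosing $i$ with probability $\tau_i/V$, where $\tau_i=\tilde{\mathbb E}[w_i\langle S^{-1/2}\bar X_i,v\rangle^2]$.

Output $\hat G=S/n$ from the round with the smallest $V$.

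We count arithmetic operations in the running time. It is enough to find a feasible $\tilde{\mathbb E}$ within $1/n\le\alpha$ of the optimum, which takes polynomial time and changes only the constants below.

### 4.3 Analysis

Condition on the event of Lemma 8. In each round write $S=S_{\rm good}+S_{\rm bad}$, according to whether the index lies in $I$.

At most $8s$ indices are ever deleted. By (V2), the deleted indices of $I$ contribute a matrix of norm at most $8\lambda$ to $\sum_{i\in I}x_ix_i^\top$. Returning to the original coordinates, in every round
$$(1-C_2\alpha)\,nG\preceq S_{\rm good}\preceq(1+C_2\alpha)\,nG.\tag{11}$$
In particular $S\succeq nG/2$.

For $i\in I$ we have $S^{-1/2}\bar X_i=Ux_i$, where $U=(\kappa n)^{1/4}S^{-1/2}G^{1/2}$. Since $\|U\|^2\le2/\omega$, (V1) and (V3) give
$$\sum_{i\in I\cap J}\tau_i\le2\alpha.$$
So whenever $V>4\alpha$, the deleted index lies outside $I$ with conditional probability at least $1/2$. There are at most $s$ such indices. Hence the probability that $V>4\alpha$ in all $8s$ rounds is at most
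$$\mathbb P\big(\mathrm{Bin}(8s,\tfrac12)\le s\big)\le e^{-9s/4}\le e^{-k}/3.$$

Otherwise the selected round has $V\le4\alpha$. It contains at most $s$ indices outside $I$, so (V2) gives $S_{\rm bad}\preceq4\alpha S$. Therefore
$$S_{\rm good}\preceq S\preceq(1-4\alpha)^{-1}S_{\rm good}.$$
By (11), $\hat G$ has relative error $O(\alpha)$. The total failure probability is at most $e^{-k}$. ∎

## 5. Proof of Theorem 2

For large $d$, the definitions give
$$m\ge d,\qquad\frac1d\le\varepsilon\le\frac14,\qquad\varepsilon m\to\infty,\qquad\frac m{\varepsilon^2d^2}\le32\,d^{-3\eta}\log^2d.\tag{12}$$

**Part (a).** The idea is that a typical planted sample is a large deviation, of probability at least about $e^{-k/2}$, for a distribution that satisfies (K). A high-confidence estimator must still be correct on it.

Let $p=m/(2n)$ and $a=\frac1{16}\sqrt{m/n}$. Generate $n$ points independently as follows. With probability $1-p$, draw a fresh $\mathcal N(0,I)$ vector. With probability $p$, take the next PSV sample and multiply it by $p^{-1/4}$. The samples run out with probability $o(1)$, so we may analyze the procedure as if their supply were unlimited.

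Run the estimator on these points. Accept $H_0$ if and only if
$$\hat G\succeq(1-a)cI,\qquad\text{where }c=1-p+\sqrt p\in[1,5/4].$$

Under $H_0$ the points are i.i.d. with Gram matrix $cI$ and fourth moments at most $6\|v\|^4$.

Under $H_1$, fix $u$, and let $P_q$ be the law of a generated point when the source is $Q_{u,q}$. The data have law $P_\varepsilon$, which we compare with $P_{\varepsilon^2}$. The Gram matrix $G'$ of $P_{\varepsilon^2}$ satisfies
$$G'\succeq(1-p+\sqrt p/2)I\succeq\tfrac34I,\qquad u^\top G'u\le1-p+\sqrt p\,(\tfrac12+\varepsilon)\le c-\sqrt p/4.$$
Each of its three Gaussian components contributes at most $3\|v\|^4$ to the fourth moment. So $P_{\varepsilon^2}$ satisfies (K) with $\kappa=16$.

Both for this law and for the null law, (K) is certified. Indeed, $\mathcal N(0,\Sigma)$ has fourth moment $3(v^\top\Sigma v)^2$, and $(v^\top\Sigma'v)^2-(v^\top\Sigma v)^2$ is SoS whenever $0\preceq\Sigma\preceq\Sigma'$. In particular, under $H_0$ the test accepts with probability $1-o(1)$.

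Now label each point by its mixture component. The likelihood ratio of the labelled $P_\varepsilon$ to the labelled $P_{\varepsilon^2}$ is $1/\varepsilon$ on the component of weight $pq$, and at most $1$ on the others.

Under $P_\varepsilon^{\otimes n}$, that component occurs $\varepsilon m/2$ times in expectation. So it occurs at most $\varepsilon m$ times with probability $1-o(1)$. On this event the likelihood ratio of the whole sample is at most $\varepsilon^{-\varepsilon m}\le e^{k/2}$. Consequently
$$P_\varepsilon^{\otimes n}\big(\hat G\not\preceq(1+a)G'\big)\le e^{k/2}e^{-k}+o(1)=o(1).$$
When $\hat G\preceq(1+a)G'$, the inequality $2ac<\sqrt p/4$ gives
$$u^\top\hat Gu\le(1+a)(c-\sqrt p/4)<(1-a)c.$$
So under $H_1$ the test rejects with probability $1-o(1)$.

**Part (b).** We follow the Hermite method of [11]. Put $\Delta=d^\eta$. Let $h_j$ be the orthonormal Hermite polynomials, and let $\nu_j=\mathbb E\,h_j(\langle Z,u\rangle)$ for $Z\sim Q_{u,\varepsilon}$.

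This marginal is symmetric with variance one, so $\nu_2$ and all odd coefficients vanish. Also $|\mathbb E_{\mathcal N(0,1+r)}h_{2j}|\le|r|^j$. Hence for $j\ge2$,
$$|\nu_{2j}|\le2^{-j}+\varepsilon(2\varepsilon)^{-j}\le\varepsilon^{1-j}.$$

On polynomials of degree at most $\Delta$ in the samples $Z_1,\dots,Z_m$, expectation under $H_1$ is the inner product in $L^2(H_0)$ with
$$\mathcal L=\mathbb E_u\sum_{\beta\in\mathbb N^m,\ |\beta|\le\Delta}\ \prod_i\nu_{\beta_i}h_{\beta_i}(\langle Z_i,u\rangle).$$
Let $u'$ be an independent copy of $u$. For $2j\le\Delta$ we have $\mathbb E\langle u,u'\rangle^{2j}\le(\Delta/d)^j$. Therefore
$$\|\mathcal L\|^2=\sum_{|\beta|\le\Delta}\mathbb E\langle u,u'\rangle^{|\beta|}\prod_i\nu_{\beta_i}^2\le\Big(1+\varepsilon^2\sum_{j\ge2}\Big(\frac\Delta{\varepsilon^2d}\Big)^j\Big)^m\le\exp\Big(\frac{2m\Delta^2}{\varepsilon^2d^2}\Big)=1+o(1).$$
Here we used $\Delta/(\varepsilon^2d)\le m\Delta^2/(\varepsilon^2d^2)\to0$, which follows from (12). Finally, by Cauchy–Schwarz,
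$$|\mathbb E_{H_1}f-\mathbb E_{H_0}f|\le\sqrt{\|\mathcal L\|^2-1}\ \sqrt{\operatorname{Var}_{H_0}f}.\qquad∎$$

## 6. Proof of Corollary 4

We use Theorem 1 to precondition robust gradient descent [19]. Put $\sigma^2=R(\theta_*)$, $r=\sqrt{\kappa k/n}$ and $e(\theta)=\|G^{1/2}(\theta-\theta_*)\|$. Then $R(\theta)=\sigma^2+e(\theta)^2$. Split the sample into three equal parts.

Apply Theorem 1 to $(X,Y)$ on the first part. With probability at least $1-\delta/3$, this gives relative error $a\le c/\log n$, where $c$ is as small a constant as we wish. Let $\theta_0$ minimize the resulting estimate of $R$. Then $R(\theta_0)\le2\sigma^2$, so $e(\theta_0)\le\sigma$. Let $\hat G$ be the block of the estimate that corresponds to $X$.

For fixed $\theta$, the vector $W=\hat G^{-1/2}X(Y-\langle\theta,X\rangle)$ has mean $\hat G^{-1/2}G(\theta_*-\theta)$. By (K) and Cauchy–Schwarz, its covariance is at most $2\kappa R(\theta)I$.

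Given $n'\gtrsim\log(1/\delta')$ fresh samples, Hopkins's polynomial-time estimator [4] returns $\hat g$ such that, with probability at least $1-\delta'$,
$$\|\hat g-\mathbb EW\|\lesssim\sqrt{\kappa R(\theta)\,(d+\log(1/\delta'))/n'}.$$
The update $\theta'=\theta+\hat G^{-1/2}\hat g$ therefore satisfies
$$e(\theta')\le2a\,e(\theta)+C\sqrt{\kappa\,(\sigma^2+e(\theta)^2)\,(d+\log(1/\delta'))/n'}.$$

Perform $J=\lceil\log n\rceil$ updates on equal batches of the second part, with $\delta'=\delta/(3J)$. As long as $e\le\sigma$, the last term is $O(\sigma r\log n)\le\sigma/2$. So $e\le\sigma$ throughout, and at the end
$$e\lesssim(2a)^J\sigma+\sigma r\log n\lesssim\sigma r\log n.$$
One more update, on the whole third part with $\delta'=\delta/3$, gives $e\lesssim a\sigma r\log n+\sigma r\lesssim\sigma r$. ∎
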